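\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pc}{\mathrm P}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Lattice Basis Reduction is P-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle\vspace{-3em}

\begin{abstract}
We prove that computing an LLL-reduced basis of an integer lattice is P-complete. Unless $\Pc=\NC$, the problem that Lenstra, Lenstra, and Lov\'asz solved in polynomial time in 1982 cannot be solved in polylogarithmic time with polynomially many processors. The result holds for every admissible choice of the reduction parameters, and it applies to any algorithm that returns any reduced basis. To our knowledge, the strongest earlier evidence of hardness was a reduction from integer GCD, which is not known to be P-hard.

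We then show that the difficulty persists when size reduction is relaxed and only the first vector is wanted. It is P-hard to predict the length of the first vector returned by the LLL algorithm in dimension $n$, even within a factor $2^{\Omega(n)}$, whatever rule selects the swaps. An analogous statement holds for insertions within blocks of size up to $n^{1-\gamma}$, for any fixed $\gamma>0$. Both theorems rest on a simulation of Boolean circuits by repeated rounding in which every rounding error is an arbitrarily small constant. Finally, we prove that the Hermite normal form of an integer matrix is P-complete, already for triangular matrices with entries in $\{-2,\ldots,2\}$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A \emph{lattice} is the set of integer combinations of linearly independent vectors $b_1,\ldots,b_n$. \emph{Basis reduction} asks for a basis of the same lattice whose vectors are short and nearly orthogonal. The standard notion is due to Lenstra, Lenstra, and Lov\'asz~\cite{LLL82}. Write $b_j^*$ for the Gram--Schmidt vectors and $\mu_{k,j}=\langle b_k,b_j^*\rangle/\norm{b_j^*}^2$. The basis is \emph{$(\delta,\eta)$-reduced} if
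\begin{align}
 |\mu_{k,j}|&\le\eta &&(1\le j<k\le n),\label{eq:size}\\
 \norm{b_{j+1}^*+\mu_{j+1,j}b_j^*}^2&\ge\delta\norm{b_j^*}^2 &&(1\le j<n).\label{eq:lovasz}
\end{align}
These are the \emph{size conditions} and the \emph{Lov\'asz conditions}. We call $(\delta,\eta)$ \emph{admissible} if $1/4<\delta<1$ and $1/2\le\eta<\sqrt\delta$. The original choice is $(3/4,1/2)$, and floating-point algorithms use $\eta>1/2$~\cite{NS09}. For admissible parameters, the LLL algorithm finds a reduced basis in polynomial time. It is a basic tool for factoring polynomials, for integer programming, for approximating closest vectors, and in cryptanalysis~\cite{LLL82,Kan87,Bab86,SE94}.

\paragraph{Hardness of basis reduction.}
The parallel complexity of this problem has been studied almost since its introduction. Von zur Gathen~\cite{vzG84} reduced integer GCD to finding short lattice vectors, and both problems appear among the open problems of Greenlaw, Hoover, and Ruzzo~\cite[Appendix~B]{GHR95}. Parallel versions of LLL perform many swaps at once~\cite{Vil92,HT98}, but their running times remain polynomial. To our knowledge, computing a reduced basis was known neither to be in $\NC$ nor to be $\Pc$-hard.

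Recently, Giliberti, Hajiaghayi, and Yun~\cite{GHY26} settled another long-standing classification question by proving that tree edge ranking is $\Pc$-complete. They encode a circuit in a greedy arithmetic procedure and show that the problem itself forces the outcome of that procedure. We carry out the same plan for lattices.

\begin{theorem}\label{thm:lll}
For every admissible $(\delta,\eta)$, computing a $(\delta,\eta)$-reduced basis of an integer lattice is $\Pc$-complete under logspace reductions.

Specifically, from a Boolean circuit with constant inputs one can construct in logarithmic space a triangular basis in $\Z^n$ with the following property. In every $(\delta,\eta)$-reduced basis of its lattice, the last coordinate of $b_n$ is nonzero if and only if the circuit outputs $1$.
\end{theorem}

Thus the problem has no $\NC$ algorithm unless $\Pc=\NC$, and no randomized one unless $\Pc\subseteq\mathrm{RNC}$. The same follows for every notion of reduction that implies \eqref{eq:size} and \eqref{eq:lovasz}.

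\paragraph{Hardness of the swaps.}
The proof of Theorem~\ref{thm:lll} uses the size conditions. Many applications need only the first vector, and for them it suffices that the basis be \emph{effectively reduced}: it satisfies \eqref{eq:lovasz}, and it satisfies \eqref{eq:size} for $k=j+1$~\cite{HG97}. One might hope that this part of LLL can be parallelized, perhaps by choosing the swaps in a better order. Our second result rules this out.

A \emph{$\beta$-local algorithm} improves a basis by inserting a shorter projected vector found within a block of $\beta$ consecutive positions. Between insertions it may do any amount of size reduction, and it stops only at an effectively reduced basis (Definition~\ref{def:local}). The LLL algorithm is $2$-local under every swap order. For larger $\beta$, insertion is the basic step of deep-insertion and block reduction~\cite{SE94}.

\begin{theorem}\label{thm:swaps}
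Fix admissible $(\delta,\eta)$. There is a constant $c>0$ such that, from a circuit with constant inputs and a unary integer $\beta\ge2$, one can construct in logarithmic space a basis in $\Z^n$ and a number $\tau$ with the following property. On this basis, every $\beta$-local algorithm returns the same first vector $b_1$ up to sign, and
\[
 \norm{b_1}\le\tau\ \text{ if the circuit outputs }0,\qquad
 \norm{b_1}\ge2^{cn/\beta}\tau\ \text{ if it outputs }1.
\]
For a circuit with $m$ gates, $n\le\beta\cdot(m+1)^{O(1)}$.
\end{theorem}

In particular, estimating the length of the first vector returned by LLL within a factor $2^{\Omega(n)}$ is $\Pc$-complete. Taking $\beta$ to be a large power of $m$ gives hardness for block size $n^{1-\gamma}$, for any fixed $\gamma>0$.

\paragraph{Hermite normal form.}
The other standard way to normalize a lattice basis is the Hermite normal form. Kannan and Bachem~\cite{KB79} compute it in polynomial time over $\Z$, and Kaltofen, Krishnamoorthy, and Saunders~\cite{KKS87} compute it in $\NC$ for univariate polynomial matrices over the rationals or a finite field. A short version of our argument separates these two cases, unless $\Pc=\NC$.

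\begin{theorem}\label{thm:hnf}
Computing the Hermite normal form of a nonsingular integer matrix is $\Pc$-complete under logspace reductions. This holds already for triangular matrices with entries in $\{-2,\ldots,2\}$ whose determinant is a power of two.
\end{theorem}

In Theorem~\ref{thm:hnf}, and in Theorem~\ref{thm:lll} for $\eta<3/4$, a circuit with $m$ gates gives dimension at most $m+3$. Logspace reductions run in polylogarithmic parallel time, so even a modest speedup would have general consequences.

\begin{corollary}\label{cor:strict}
Fix $0<\gamma<1$. Suppose that polynomially many processors can compute, in time $O(n^{1-\gamma})$, either a $(3/4,1/2)$-reduced basis or the Hermite normal form of every basis in $\Z^n$ with $O(n^2)$-bit entries. Then polynomially many processors can evaluate every Boolean circuit of size $m$ in time $O(m^{1-\gamma})$.
\end{corollary}

\begin{table}[htbp]
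\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Task & Covers & Result\\
\midrule
Find a $(\delta,\eta)$-reduced basis & any reduced basis & $\Pc$-complete\\
Estimate the output length $\norm{b_1}$ within $2^{\Omega(n)}$ & LLL with any swap order & $\Pc$-complete\\
Estimate the output length $\norm{b_1}$ within $2^{\Omega(n/\beta)}$ & any $\beta$-local algorithm & $\Pc$-hard\\
Find the Hermite normal form & bounded entries & $\Pc$-complete\\
\bottomrule
\end{tabular}
\caption{Our results for lattices of dimension $n$.}
\end{table}

\paragraph{What remains open.}
We do not classify integer GCD. Nor do we classify the weaker tasks of finding, by an arbitrary method, an effectively reduced basis or a vector within a factor $2^{(n-1)/2}$ of the shortest. Appendix~\ref{sec:related} discusses further related work.

\section{Technical overview}\label{sec:overview}

\subsection{Hardness of basis reduction}
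Our intermediate problem is the evaluation of a \emph{rounding program}. Each instruction computes an affine function of the earlier values and rounds it to the nearest integer. For bits $x,y$, rounding $5/4-(x+y)/2$ gives their NAND, so such programs can simulate circuits.

\paragraph{Rounding programs and lattices.}
A program defines a triangular lattice with one coordinate per instruction. That coordinate records the difference between an integer and the affine function it should approximate. We scale the coordinates so steeply that all reduced bases have the same Gram--Schmidt vectors, up to sign. The size conditions on the last basis vector then say that each integer is within $\eta$ of its affine function. If the true rounding errors are smaller than $1-\eta$, this forces the true execution.

\paragraph{Circuits and rounding programs.}
The NAND instruction above has error $1/4$, so it works only for $\eta<3/4$. No affine function of two bits does better. We get around this by storing the product of every set of at most $d-1$ gate values. Updating these products after a new gate requires a product of $d$ earlier bits $u_1,\ldots,u_d$. The polynomial
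\[
 \prod_{j=1}^d u_j-\prod_{j=1}^d\Bigl(u_j-\frac12\Bigr)
\]
has degree at most $d-1$, so it is an affine function of the stored products. It differs from the required product by exactly $2^{-d}$. Rounding it restores the invariant, and the degree never grows.

\subsection{Hardness of the swaps}
For Theorem~\ref{thm:swaps}, we scale the coordinates in the opposite direction, and very gently. The Gram--Schmidt norms now decrease slowly along the basis, except that the last one is smaller by a constant factor. The last vector therefore moves toward the front, and each position it passes executes one instruction of the program.

A swap also changes the norms left behind, which could trigger other swaps. Small rounding errors prevent this. The norms behind the moving vector barely change, so every possible improvement advances that one vector. The order of operations is then irrelevant.

To create a gap, we append many instructions whose error is zero exactly when the circuit outputs $0$. While it passes them, the moving vector either keeps its projected length or grows exponentially.

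\section{Preliminaries}\label{sec:prelim}

\subsection{Lattice basics}
Let $b_1,\ldots,b_n$ be a basis of a lattice $L$. Its \emph{flag} is the chain of real subspaces $V_j=\operatorname{span}(b_1,\ldots,b_j)$. Put $L_j=L\cap V_j$, and let $\pi_j$ be the orthogonal projection onto $V_{j-1}^{\perp}$. Then
\[
 b_j^*=\pi_j(b_j),\qquad \norm{b_j^*}=\det L_j/\det L_{j-1}.
\]
The vector $b_j^*$ generates $\pi_j(L_j)$, so the lattice and the flag determine it up to sign. The left side of \eqref{eq:lovasz} equals $\norm{\pi_j(b_{j+1})}^2$.

A vector $u\in L_k\setminus L_{k-1}$ has a nonzero integer coefficient on $b_k^*$. Hence
\begin{equation}\label{eq:last}
 \norm{\pi_j(u)}\ge\norm{b_k^*}\qquad\text{for all }j\le k.
\end{equation}
All our notions are invariant under scaling the whole lattice, so we may construct rational bases and then clear denominators.

\subsection{Complexity preliminaries}
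A \emph{circuit} with $m$ gates defines bits $z_1,\ldots,z_m$ by
\begin{equation}\label{eq:circuit}
 z_1=1,\qquad z_k=1-z_{a(k)}z_{b(k)}\quad(2\le k\le m),
\end{equation}
where $a(k),b(k)<k$ may coincide. Its output is $z_m$. Deciding whether $z_m=1$ is the topologically ordered NAND circuit value problem, which is $\Pc$-complete under logspace reductions~\cite{Lad75}, \cite[Chapter~6]{GHR95}. Any circuit of fan-in two with a given input can be put in this form with a constant-factor increase in size.

We call a search problem \emph{$\Pc$-complete} if it is solvable in polynomial time and there is a logspace map from circuits to instances such that $z_m$ can be read off, in logarithmic space, from any valid solution. We use the fact that the product of a list of binary integers can be computed in logarithmic space~\cite{CDL01}.

\section{P-completeness of basis reduction}\label{sec:lll}

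\begin{definition}[Rounding program]
A \emph{rounding program} of length $s$ is a list of affine functions $f_i(x_1,\ldots,x_{i-1})$, $1\le i\le s$, with rational coefficients. It has \emph{error at most $\eps<1/2$} if there are integers $y_1,\ldots,y_s$ whose \emph{residues}
\[
 r_i=y_i-f_i(y_1,\ldots,y_{i-1})
\]
satisfy $|r_i|\le\eps$. These integers are unique, by induction on $i$, and form the \emph{trace} of the program.
\end{definition}

\paragraph{Roadmap.}
Section~\ref{sec:lattice} builds a lattice in which every reduced basis exhibits the residues of a given program. Section~\ref{sec:program} simulates a circuit by a program of small error. Section~\ref{sec:together} combines the two.

\subsection{Rounding programs to basis reduction}\label{sec:lattice}
Fix a program of length $s$ and error at most $\eps$, together with positive rational \emph{weights} $w_0,\ldots,w_s$. Let $F_i(x_0,\ldots,x_{i-1})$ be the linear form obtained from $f_i$ by multiplying its constant term by $x_0$. Define a linear map $\Phi$ on $\mathbb R^{s+1}$, with coordinates indexed by $0,\ldots,s$, by
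\begin{equation}\label{eq:phi}
 \Phi(x)_0=w_0x_0,\qquad
 \Phi(x)_i=w_i\bigl(x_i-F_i(x_0,\ldots,x_{i-1})\bigr)\quad(1\le i\le s).
\end{equation}
The \emph{program lattice} is $L=\Phi(\Z^{s+1})$, of dimension $n=s+1$.

Let $e_i$ be the $i$-th unit vector and put $c_i=\Phi(e_i)$. The vector $c_i$ vanishes in the coordinates below $i$ and equals $w_i$ in coordinate $i$. Therefore the \emph{program basis}
\[
 (c_s,c_{s-1},\ldots,c_0)
\]
is triangular, with Gram--Schmidt vectors $w_se_s,\ldots,w_0e_0$. The trace gives the lattice vector
\begin{equation}\label{eq:v}
 v=\Phi(1,y_1,\ldots,y_s)=(w_0,\,w_1r_1,\,\ldots,\,w_sr_s).
\end{equation}

\begin{lemma}[Forced execution]\label{lem:forced}
Let $(\delta,\eta)$ be admissible and put $\alpha=1/(\delta-\eta^2)$. Suppose that $\eps<1-\eta$ and $w_{i-1}=Mw_i$ for $1\le i\le s$, where $M>\alpha^{(n-1)/2}$. Then every $(\delta,\eta)$-reduced basis $b_1,\ldots,b_n$ of $L$ has $b_n=\pm v$.
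\end{lemma}

\begin{proof}
Write the program basis as $a_1,\ldots,a_n$, so that $\norm{a_{j+1}^*}=M\norm{a_j^*}$. Conditions \eqref{eq:size} and \eqref{eq:lovasz} give $\norm{b_j^*}^2\le\alpha\norm{b_{j+1}^*}^2$, and $\alpha>1$.

We first show that the two bases have the same flag. Suppose that their first $j-1$ vectors span the same subspace, so that they define the same projection $\pi_j$. Apply \eqref{eq:last} to $a_j$ and the reduced basis. For some $k\ge j$,
\[
 \norm{a_j^*}\ge\norm{b_k^*}\ge\alpha^{-(n-1)/2}\norm{b_j^*}>\norm{b_j^*}/M.
\]
If $b_j$ were outside $\operatorname{span}(a_1,\ldots,a_j)$, then \eqref{eq:last}, applied to $b_j$ and the program basis, would give $\norm{b_j^*}\ge M\norm{a_j^*}$. This is a contradiction. So the first $j$ vectors also span the same subspace. By induction the flags agree, and $b_j^*=\pm a_j^*$ for all $j$.

Write $b_n=\Phi(x)$ with $x\in\Z^{s+1}$. Since $b_n^*=\pm w_0e_0$, we have $x_0=\pm1$, and after changing the sign of $b_n$ we may take $x_0=1$. For $1\le i\le s$, the coefficient $\mu_{n,n-i}$ equals $\pm\Phi(x)_i/w_i$. The size conditions therefore read
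\[
 |x_i-f_i(x_1,\ldots,x_{i-1})|\le\eta .
\]
If $x$ agrees with the trace before position $i$, then $|x_i-y_i|\le\eta+\eps<1$, so $x_i=y_i$. By induction, $b_n=v$.
\end{proof}

\subsection{Circuits to rounding programs}\label{sec:program}
The next lemma makes the error as small as we wish. It also gives all residues the same absolute value, which we use in Section~\ref{sec:swaps}.

\begin{lemma}[Small-error simulation]\label{lem:program}
Fix an integer $d\ge2$ and let $\eps=2^{-d}$. From a circuit with $m$ gates one can construct in logarithmic space a rounding program of length $\ell=(m+1)^{d-1}$ such that
\begin{enumerate}[label=(\alph*),nosep]
\item all coefficients lie in $\eps\Z$ and are bounded in terms of $d$ alone;
\item $|r_i|=\eps$ for every $i$;
\item $y_\ell=z_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $S\subseteq[m]$, write $z_S=\prod_{k\in S}z_k$. A set $S=\{k_1>\cdots>k_t\}$ with $1\le t\le d-1$ receives the index
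\[
 \iota(S)=\sum_{j=1}^t k_j(m+1)^{d-1-j}\in[1,\ell-1].
\]
These indices are distinct, and $\max T<\max S$ implies $\iota(T)<\iota(S)$. Write $X_S$ for the variable $x_{\iota(S)}$, and let $X_\varnothing$ be the constant $1$. We arrange that $y_{\iota(S)}=z_S$.

The instruction for $S=\{1\}$ is the constant $1+\eps$. Now let $k=\max S\ge2$ and $S'=S\setminus\{k\}$. List the elements of $S'$, then $a(k)$ and $b(k)$, and pad with copies of $1$ to obtain exactly $d$ gate indices $g_1,\ldots,g_d$. Repetitions are allowed, and all these indices are smaller than $k$. By \eqref{eq:circuit},
\begin{equation}\label{eq:update}
 z_S=z_{S'}-\prod_{j=1}^d z_{g_j}.
\end{equation}
For $J\subseteq[d]$, put $T(J)=\{g_j:j\in J\}$, and define
\begin{equation}\label{eq:instruction}
 f_{\iota(S)}=X_{S'}+\sum_{J\subsetneq[d]}\Bigl(-\frac12\Bigr)^{d-|J|}X_{T(J)}.
\end{equation}
Every set on the right has at most $d-1$ elements, all smaller than $k$. So the instruction uses only earlier variables.

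Suppose inductively that those variables have their intended values. Since the $z_k$ are bits, $z_{T(J)}=\prod_{j\in J}z_{g_j}$ even when indices repeat. The sum in \eqref{eq:instruction} is thus the expansion of $\prod_j(z_{g_j}-1/2)$ without its term for $J=[d]$. By \eqref{eq:update}, the instruction evaluates to
\[
 z_{S'}+\prod_{j=1}^d\Bigl(z_{g_j}-\frac12\Bigr)-\prod_{j=1}^d z_{g_j}=z_S\pm2^{-d}.
\]
Hence $y_{\iota(S)}=z_S$, with residue $\pm\eps$.

Every unused index below $\ell$ receives the constant instruction $\eps$, and the last instruction is $f_\ell=X_{\{m\}}+\eps$. This proves (b) and (c). Each instruction is a sum of at most $2^d$ terms with coefficients in $\eps\Z\cap[-2,2]$, which gives (a). For fixed $d$, an instruction is determined by the base-$(m+1)$ digits of its index and the description of one gate. So the construction takes logarithmic space.
\end{proof}

\subsection{Combining the reductions}\label{sec:together}

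\begin{proof}[Proof of Theorem~\ref{thm:lll}]
The LLL algorithm solves the problem in polynomial time~\cite{LLL82}. For hardness, let $d\ge2$ be the smallest integer with $\eps=2^{-d}<1-\eta$. It exists because $\eta<\sqrt\delta<1$.

Take the program of Lemma~\ref{lem:program} and append the instruction $f_s=\eps x_\ell$, where $s=\ell+1$. Its trace value is $0$ and its residue is $r_s=-\eps z_m$. Put $n=s+1$ and choose
\[
 M=2^{n\lceil\log_2\alpha\rceil},\qquad w_i=2^dM^{s-i}\quad(0\le i\le s),
\]
with $\alpha$ as in Lemma~\ref{lem:forced}. The program basis has integer entries of $O(n^2)$ bits and can be written in logarithmic space.

By Lemma~\ref{lem:forced}, every reduced basis ends with $\pm v$. By \eqref{eq:v}, the last coordinate of $v$ is $w_sr_s=-z_m$. For $\eta<3/4$ we have $d=2$, and hence $n=m+3$.
\end{proof}

\section{Hardness of the swaps}\label{sec:swaps}

Fix admissible $(\delta,\eta)$. We first define the algorithms covered by Theorem~\ref{thm:swaps}.

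\begin{definition}[Local algorithm]\label{def:local}
Let $b_1,\ldots,b_n$ be the current basis. A \emph{$\beta$-insertion} chooses positions $j<k\le\min\{n,j+\beta-1\}$ and a vector $u\in L_k\setminus L_{k-1}$ with
\begin{equation}\label{eq:improve}
 \norm{\pi_j(u)}^2<\delta\norm{b_j^*}^2 .
\end{equation}
It replaces the basis by any basis of $L$ that has the same flag as the list
\[
 (b_1,\ldots,b_{j-1},\,u,\,b_j,\ldots,b_{k-1},\,b_{k+1},\ldots,b_n).
\]
A \emph{$\beta$-local algorithm} applies any sequence of $\beta$-insertions and flag-preserving changes of basis, and stops only at an effectively reduced basis.
\end{definition}

Size reduction preserves the flag. An LLL swap is the insertion with $k=j+1$ and $u=b_{j+1}$, and simultaneous swaps at disjoint pairs of positions can be performed one after another. We do not require $u$ to be shortest in its block, and we place no limit on the computation used to choose it.

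Section~\ref{sec:instance} constructs the instance. Section~\ref{sec:dynamics} determines every insertion that is possible on it.

\subsection{The instance}\label{sec:instance}
Put $\kappa=(1-\sqrt\delta)^2/4<1/16$. Since $(1+\kappa)^{-1}\ge1-\kappa\ge1-\sqrt\kappa$, we have
\begin{equation}\label{eq:kappa}
 (1+\kappa)^{-1}-\sqrt\kappa\ge\sqrt\delta,
 \qquad\text{and in particular}\qquad (1+\kappa)^{-2}\ge\delta .
\end{equation}
Choose a constant $d\ge2$ such that $\eps=2^{-d}$ satisfies $12\eps^2\le\kappa$ and $\eps<1-\eta$.

Start with the $\ell$ instructions of Lemma~\ref{lem:program}, and append $\ell/\eps^2$ copies of the instruction $\eps x_\ell$. Call these $H=\ell(1+\eps^{-2})$ instructions the \emph{main instructions}. The first $\ell$ have residue $\pm\eps$, and the others have residue $-\eps z_m$.

After each main instruction, insert $\beta-1$ copies of the constant instruction $0$, and renumber the variables accordingly. These instructions have residue $0$. The program now has length $s=\beta H$ and consists of $H$ \emph{groups}, each beginning with a main instruction. Let
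\[
 g=1+3\eps^2,\qquad w_0=\tfrac12,\qquad w_i=g^h\quad\text{for $i$ in group }h\in[H].
\]
The instance is the program basis for these weights, in dimension $n=s+1$. For the vector $v=(v_0,\ldots,v_s)$ of \eqref{eq:v}, put
\[
 N_i=v_0^2+\cdots+v_i^2,\qquad \tau=g^\ell/2 .
\]

\begin{lemma}[Slow growth]\label{lem:growth}
The sequences $(w_i)$ and $(N_i)$ are nondecreasing, and the following hold for indices up to $s$.
\begin{enumerate}[label=(\alph*),nosep]
\item $N_i\le w_i^2/4$ for $i\ge1$.
\item $w_{i'}^2\le(1+\kappa)w_i^2$ for $1\le i\le i'\le i+\beta$.
\item $N_{i'}\le(1+\kappa)N_i$ for $0\le i\le i'\le i+\beta$.
\item $\norm v\le\tau$ if $z_m=0$, and $\norm v\ge2^\ell\tau$ if $z_m=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sequences are nondecreasing by definition, and both are constant on each group. Put $\sigma_h=N_{h\beta}/g^{2h}$. Then $\sigma_0=1/4$ and
\[
 \sigma_h=g^{-2}\sigma_{h-1}+\rho_h^2,
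\]
where $\rho_h\in\{0,\pm\eps\}$ is the residue of the $h$-th main instruction. Since $\eps^2\le1/12$,
\[
 1-6\eps^2\le g^{-2}\le(1+6\eps^2)^{-1}\le1-4\eps^2 .
\]
By induction, $\sigma_h\le1/4$ for all $h$, which proves (a). Likewise, $\sigma_h\ge1/6$ whenever $\rho_1,\ldots,\rho_h$ are all nonzero.

An interval $(i,i']$ of length at most $\beta$ contains at most one main instruction. So (b) follows from $g^2\le1+7\eps^2\le1+\kappa$.

For (c), it suffices to consider a group $h$ with $\rho_h\ne0$. Then all earlier main residues are nonzero too, so $\sigma_h\ge1/6$ and
\[
 N_{(h-1)\beta}=N_{h\beta}-\eps^2g^{2h}\ge(1-6\eps^2)N_{h\beta}.
\]
Now use $(1-6\eps^2)^{-1}\le1+12\eps^2\le1+\kappa$.

Finally, if $z_m=0$, then $\norm v^2=N_{\ell\beta}\le g^{2\ell}/4$. If $z_m=1$, then $\norm v^2\ge g^{2H}/6$. Bernoulli's inequality gives $g^{1/\eps^2}\ge4$, so $g^H\ge4^\ell g^\ell$. Hence $\norm v\ge(2/\sqrt6)\,4^\ell\tau\ge2^\ell\tau$.
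\end{proof}

\subsection{Every insertion advances the same vector}\label{sec:dynamics}
For $0\le p\le s$, consider the list
\[
 B_p=(c_s,\ldots,c_{p+1},\ v,\ c_p,\ldots,c_1).
\]
It is a basis of $L$, because $v=c_0+\sum_{i\ge1}y_ic_i$. The input basis has the same flag as $B_0$, and $B_s$ begins with $v$.

Let $\Lambda_p$ be the lattice generated by $c_{p+1},\ldots,c_s$. By \eqref{eq:phi}, it consists of the vectors of $L$ that vanish in coordinates $0,\ldots,p$. Also by \eqref{eq:phi}, if the first nonzero coordinate of a vector of $L$ has index $i$, then that coordinate is an integer multiple of $w_i$.

\begin{lemma}[Gram--Schmidt norms]\label{lem:profile}
In $B_p$, the squared Gram--Schmidt norm of $v$ is $N_p$. That of $c_i$ is $w_i^2$ for $i>p$, and is $w_i^2N_{i-1}/N_i$ for $i\le p$.
\end{lemma}

\begin{proof}
The vectors $c_s,\ldots,c_i$ span the coordinate subspace on $i,\ldots,s$ and generate a lattice of determinant $w_i\cdots w_s$. The distance from $v$ to this subspace is $\sqrt{N_{i-1}}$. This gives the claims for $v$ and for $i>p$.

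For $i\le p$, the prefix of $B_p$ ending at $c_i$ therefore has determinant $w_i\cdots w_s\sqrt{N_{i-1}}$. The preceding prefix has determinant $w_{i+1}\cdots w_s\sqrt{N_i}$. Dividing gives the last claim.
\end{proof}

\begin{lemma}[Forced insertions]\label{lem:insertion}
If the current basis has the flag of $B_p$, then every $\beta$-insertion produces the flag of $B_q$ for some $q>p$.
\end{lemma}

\begin{proof}
The possible insertions and their resulting flags depend only on the current flag, so we may assume that the basis is $B_p$. Consider an insertion of $u$ with positions $j<k$. By \eqref{eq:last} and \eqref{eq:improve},
\begin{equation}\label{eq:drop}
 \norm{b_k^*}^2<\delta\norm{b_j^*}^2 .
\end{equation}

\emph{Position $k$ holds $v$.} Suppose instead that $b_k=c_i$. Define $i'$ by $b_j=c_{i'}$, or put $i'=p$ if $b_j=v$. In both cases $1\le i\le i'\le i+\beta$. Lemma~\ref{lem:profile} and Lemma~\ref{lem:growth}(a) give $\norm{b_j^*}^2\le w_{i'}^2$. Lemma~\ref{lem:profile}, Lemma~\ref{lem:growth}(b,c), and \eqref{eq:kappa} then give
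\[
 \norm{b_k^*}^2\ge\frac{w_i^2}{1+\kappa}\ge\frac{w_{i'}^2}{(1+\kappa)^2}\ge\delta\norm{b_j^*}^2,
\]
contradicting \eqref{eq:drop}.

Hence $b_k=v$ and $b_j=c_q$ for some $q$ with $p<q<p+\beta$. We can write
\[
 u=tv+\lambda,\qquad t\in\Z\setminus\{0\},\quad\lambda\in\Lambda_p .
\]
The projection $\pi_j$ keeps coordinates $0,\ldots,q$, and $\norm{b_j^*}=w_q$.

\emph{The vector $\lambda$ lies in $\Lambda_q$.} The vectors $u$ and $tv$ agree in coordinates $0,\ldots,p$, so \eqref{eq:improve} implies $t^2N_p<w_q^2$. By Lemma~\ref{lem:growth}(c), every $i$ with $p<i\le q$ satisfies
\[
 t^2v_i^2\le t^2(N_q-N_p)\le\kappa t^2N_p<\kappa w_q^2 .
\]
Suppose that $\lambda\notin\Lambda_q$, and let $i\in(p,q]$ be the index of its first nonzero coordinate. Then $|\lambda_i|\ge w_i\ge w_q/(1+\kappa)$ by Lemma~\ref{lem:growth}(b). Using \eqref{eq:kappa},
\[
 \norm{\pi_j(u)}\ge|\lambda_i|-|tv_i|\ge\bigl((1+\kappa)^{-1}-\sqrt\kappa\bigr)w_q\ge\sqrt\delta\,w_q,
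\]
contradicting \eqref{eq:improve}.

The new flag is that of $(c_s,\ldots,c_{q+1},u,c_q,\ldots,c_1)$. Since $u\in tv+\Lambda_q$ with $t\ne0$, this is the flag of $B_q$.
\end{proof}

\begin{lemma}[No early stop]\label{lem:stop}
For $p<s$, no basis of $L$ with the flag of $B_p$ is effectively reduced.
\end{lemma}

\begin{proof}
Let $j=s-p$, the position of $c_{p+1}$ in $B_p$. Any basis with this flag has $b_j^*=\pm w_{p+1}e_{p+1}$ and $b_{j+1}=\pm(v+\lambda)$ for some $\lambda\in\Lambda_p$. Therefore
\[
 |\mu_{j+1,j}|=\bigl|r_{p+1}+\lambda_{p+1}/w_{p+1}\bigr|,
\]
where $\lambda_{p+1}/w_{p+1}$ is an integer. If $|\mu_{j+1,j}|\le\eta$, this integer is zero, because $\eta+\eps<1$. Lemma~\ref{lem:growth}(a) then gives
\[
 \norm{\pi_j(b_{j+1})}^2=N_{p+1}\le w_{p+1}^2/4<\delta\norm{b_j^*}^2,
\]
so the Lov\'asz condition fails at position $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:swaps}]
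The input has the flag of $B_0$. By Lemma~\ref{lem:insertion}, every basis reached by a $\beta$-local algorithm has the flag of some $B_p$. By Lemma~\ref{lem:stop}, the algorithm can stop only when $p=s$. Then $b_1$ and $v$ generate the same rank-one lattice, so $b_1=\pm v$.

Lemma~\ref{lem:growth}(d) gives the two bounds on $\norm{b_1}$ with gap $2^\ell$. Here $\ell=(m+1)^{d-1}$ and $n=\beta\ell(1+\eps^{-2})+1$. So $n\le\beta\cdot(m+1)^{O(1)}$, and $\ell\ge cn/\beta$ for $c=1/(2+\eps^{-2})$.

Multiplying the basis and $\tau$ by $2\eps^{-2H-1}$ turns all entries into integers of $O(H)$ bits. Each weight becomes a power of two times a power of the integer $\eps^{-2}+3$. The instance can therefore be written in logarithmic space.
\end{proof}

\section{P-completeness of the Hermite normal form}\label{sec:hnf}

The \emph{Hermite normal form} of a nonsingular integer matrix $A$ is the unique lower triangular matrix $G=AU$, with $U$ unimodular, such that $G_{kk}>0$ and $0\le G_{kj}<G_{kk}$ for $j<k$. The definition already fixes the flag and the direction of rounding, so we need neither weights nor small errors.

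\begin{proof}[Proof of Theorem~\ref{thm:hnf}]
The normal form is computable in polynomial time~\cite{KB79}. Given a circuit \eqref{eq:circuit}, define an $(m+1)\times(m+1)$ matrix $A$ by
\begin{align*}
 (Ax)_1&=x_1,\\
 (Ax)_k&=2x_k+x_{a(k)}+x_{b(k)}-2x_1\qquad(2\le k\le m),\\
 (Ax)_{m+1}&=2x_{m+1}+x_m .
\end{align*}
It is lower triangular, has entries in $\{-2,\ldots,2\}$ and determinant $2^m$, and can be written in logarithmic space.

Let $G=AU$ be its Hermite normal form. The unimodular matrix $U=A^{-1}G$ is lower triangular with positive diagonal, so its diagonal entries are $1$. Hence $G$ has the same diagonal as $A$. The first column $x$ of $U$ therefore satisfies $x_1=1=z_1$ and $(Ax)_k\in\{0,1\}$ for $k\ge2$.

Let $2\le k\le m$, and suppose that $x_j=z_j$ for all $j<k$. The condition
\[
 2x_k+z_{a(k)}+z_{b(k)}-2\in\{0,1\}
\]
forces $x_k=0$ if both input bits are $1$, and $x_k=1$ otherwise. Thus $x_k=z_k$. Finally, $G_{m+1,1}=2x_{m+1}+z_m$ lies in $\{0,1\}$, so it equals $z_m$.
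\end{proof}

\appendix
\section{Further related work}\label{sec:related}

\paragraph{Sequential arithmetic procedures.}
The closest earlier hardness results are those of Karloff and Ruzzo~\cite{KR89}, who proved that the iterated mod and superincreasing knapsack problems are $\Pc$-complete. The idea that repeated rounding can evaluate a circuit goes back to them, and Theorem~\ref{thm:hnf} is a direct application of it. The greedy allocation problem of~\cite{GHY26} is another procedure of this kind. The additional ingredients for Theorems~\ref{thm:lll} and~\ref{thm:swaps} are the simulation with small errors and the lattices that force its execution.

\paragraph{Origins of the techniques.}
Rounding against a triangular basis is Babai's nearest-plane procedure~\cite{Bab86}, and the extra coordinate in \eqref{eq:phi} is Kannan's embedding~\cite{Kan87}. Introducing a variable for each low-degree monomial is the linearization of Sherali and Adams~\cite{SA90}. Approximating a product of bits by a polynomial of lower degree is classical; see Linial and Nisan~\cite{LN90}. That a steep Gram--Schmidt profile fixes the flag follows from the standard estimates of~\cite{LLL82}.

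\paragraph{Weaker notions of reduction.}
Seysen~\cite{Sey93} reduces a triangular basis by a blockwise recursion that leaves coefficients of size $n^{O(\log n)}$. Fast recursive algorithms~\cite{KEF21,RH23} also relax \eqref{eq:size} or \eqref{eq:lovasz}, and they need not be local in the sense of Definition~\ref{def:local}. Our theorems do not exclude $\NC$ algorithms for such relaxed tasks. They show that, unless $\Pc=\NC$, an $\NC$ algorithm for short vectors can neither compute a fully reduced basis nor reproduce the outcome of LLL swaps on its input basis.

\end{document}
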